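\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\PrePer}{PrePer}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Horseshoe Reduction and Uniform Boundedness of Preperiodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{periodic points, bad reduction, uniform boundedness, dynamical systems}
\subjclass[2020]{37P05, 37P35 (primary); 11D41, 11G30 (secondary)}

\begin{abstract}
We prove the uniform boundedness conjecture of Morton and Silverman, over each fixed number field, for every one-parameter family of monic polynomials of odd degree at least five that is separable at infinity, and for families of polynomials and of rational maps in every degree. We do so by showing that primes of bad reduction of one type, however many there are, can be ignored in bounding the primitive period of a rational periodic point.
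\end{abstract}

\maketitle

\section{Introduction}
We study the rational preperiodic points of a morphism $\phi:\P^1\to\P^1$ defined over a number field. One prime of good reduction bounds the primitive period of a rational periodic point, both on the line \cite{MS1} and on any smooth projective variety \cite{Hutz}. The bound grows with the prime, so it gives nothing uniform for a family whose members can have bad reduction at all small primes. Morton and Silverman \cite{MS1} conjectured that the number of rational preperiodic points is nevertheless bounded in terms of the degree of the map and the degree of the field. Our aim is to prove uniform bounds, over each fixed number field, for large classes of such families.

A point $x$ is \emph{periodic} if $\phi^n(x)=x$ for some $n\geq1$, and the smallest such $n$ is its \emph{primitive period}. It is \emph{preperiodic} if its forward orbit is finite. The following notation is used throughout.
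\begin{itemize}
\item $K$ is a number field, and $S$ is a finite set of places of $K$ containing the archimedean ones.
\item A finite place $v$ is identified with its valuation, normalized by $v(K^*)=\Z$ and extended to $\overline K$.
\item $\phi\in K(z)$ has degree $d\geq2$.
\item $\Per(\phi,K)$ and $\PrePer(\phi,K)$ are the sets of periodic and preperiodic points in $\P^1(K)$.
\item A tilde denotes reduction.
\end{itemize}

In Section \ref{sect2} we define \emph{horseshoe reduction of order $\mu$}. This is the kind of bad reduction in which the Julia set is a Cantor set with $d$ branches, all having the same expansion factor, of valuation $-\mu$. For example, if $v\nmid d$ and $v(c)<0$, then $z^d+c$ has horseshoe reduction of order $-(d-1)v(c)/d$.

In Section \ref{sect3} we bound the primitive period as follows.

\begin{thm}\label{thm_period}
Let $m\geq4$ be an even integer. There is an integer $N=N(K,S,d,m)$ with the following property. Suppose that at every $v\notin S$ the map $\phi$ has either good reduction or horseshoe reduction of order divisible by $m$. Then the primitive period of every point of $\Per(\phi,K)$ divides $N$. In particular, $\#\Per(\phi,K)\leq d^N+1$.
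\end{thm}

The bounds in \cite{Benedetto,CP,MS1} depend on the set of all bad primes, or on its size. In Theorem \ref{thm_period} the horseshoe primes are unrestricted. Here are two consequences.

\begin{cor}\label{cor_period}
The number of $K$-rational periodic points is bounded in terms of $K$, $S$, and $d$ for
\begin{enumerate}
\item all monic polynomials of odd degree $d\geq5$ whose coefficients are $S$-integers, apart from the constant term, which is any element of $K$;
\item all $z^2+c$ such that, for every $v\notin S$, $v(c)$ is non-negative or divisible by $8$.
\end{enumerate}
\end{cor}

In Section \ref{sect4} we prove our main result, which counts all preperiodic points. Consider a family of polynomials
\begin{equation}\label{eq_family}
\phi_t(z)=a_dz^d+a_{d-1}(t)z^{d-1}+\cdots+a_0(t),\qquad a_d\in K^*,\quad a_i\in K[t],
\end{equation}
with some $a_i$ non-constant. Write
\begin{equation*}
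\rho=\max_{i<d}\frac{\deg a_i}{d-i}=\frac rs\quad\text{in lowest terms},
\qquad
\phi_\infty(z)=a_dz^d+\sum_{i<d}\alpha_iz^i,
\end{equation*}
where $\alpha_i$ is the coefficient of $t^{\rho(d-i)}$ in $a_i$, and is $0$ if this exponent is not an integer. We call the family \emph{separable at infinity} if $\phi_\infty$ has no repeated root, and we call $m=(d-1)r$ its \emph{exponent}.

\begin{thm}\label{thm_main}
Let $\phi_t$ be separable at infinity with even exponent $m\geq4$. The condition on $m$ is automatic if $d\geq5$ is odd. Then there is a constant $B$, depending only on $K$ and the family, such that
\begin{equation*}
\#\PrePer(\phi_t,K)\leq B\quad\text{for all }t\in K.
\end{equation*}
\end{thm}

\begin{cor}\label{cor_main}
Over every number field, uniform boundedness of preperiodic points holds for the following families.
\begin{enumerate}
\item $P(z)+t$ and $P(z)+tz$, for any polynomial $P$ of odd degree $d\geq5$.
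\item Any polynomial in $z$ and $t$ of odd total degree $d\geq5$ that contains the monomial $z^d$ and whose degree $d$ part is squarefree.
\item $z^2+c(t)$, for any polynomial $c$ whose degree is a multiple of $4$ and at least $8$.
\end{enumerate}
\end{cor}

The closest earlier result is the recent theorem of Zhang \cite{Zhang}, who proved uniform boundedness for $z^d+c$ over every number field when $d\geq4$, and over fields not containing $\sqrt{-3}$ when $d=3$. Before that, the conjecture was known for Latt\`es maps by Merel's theorem \cite{Merel}, for specially constructed families of Ingram \cite{Ingram} and Pasten \cite{Pasten}, and for polynomials under a generalization of the $abc$ conjecture by Looper \cite{Looper1,Looper2}.

We take from Zhang the idea that divisibility of valuations at the bad primes produces points on finitely many Fermat curves. At the good primes, his proof uses the symmetries $z\mapsto\zeta z$ of $z^d+c$ to obtain three-term relations among units. A general map has no symmetries. Our substitute is the cross-ratio $\lambda$ of four points $x,\phi(x),y,\phi(y)$ of one cycle. For suitable $y$, at each good prime $\lambda$ is a unit and $1-\lambda$ has \emph{even} valuation. This leads to the generalized Fermat equation of signature $(m,m,2)$.

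The method also applies to maps that are not polynomials.

\begin{thm}\label{thm_rational}
The conclusion of Theorem \ref{thm_main} holds for
\begin{enumerate}
\item $\phi_t(z)=R(z)+t^2$, where $R\in K(z)$ has degree $d\geq2$ and $d$ distinct finite poles;
\item $\phi_t(z)=P(1/z)+t$, where $P\in K[z]$ has odd degree $d\geq3$.
\end{enumerate}
\end{thm}

For odd exponents we control everything in the primitive period except a power of $2$.

\begin{thm}\label{thm_odd}
Let the family \eqref{eq_family} be separable at infinity with exponent $m\geq3$. This holds for all $P(z)+t$ with $\deg P\geq4$. There is an integer $N$, depending only on $K$ and the family, such that for all $t\in K$ every point of $\Per(\phi_t,K)$ has primitive period $2^an'$ with $a\geq0$ and $n'\mid N$.
\end{thm}

We do not know how to bound $a$ when $m$ is odd. Thus Theorem \ref{thm_main} does not contain the even degree cases of \cite{Zhang}, and it does not reach the full family $z^2+c$. As in \cite{Zhang}, our constants depend on $K$ and not only on $[K:\Q]$.

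\section{Good Reduction and Horseshoe Reduction}\label{sect2}
In this section $F$ is any field with a discrete valuation $v$, normalized by $v(F^*)=\Z$ and extended to $\overline F$. We write $\O$ for the valuation ring of $\overline F$. The map $\phi\in F(z)$ has degree $d\geq2$. A \emph{cycle of length $n$} is a sequence $(x_i)_{i\in\Z/n\Z}$ of distinct points with $\phi(x_i)=x_{i+1}$.

\begin{defn}
The map $\phi$ has \emph{good reduction} if some $\PGL_2(F)$-conjugate of $\phi$ is given by two binary forms of degree $d$ with integral coefficients and unit resultant.
\end{defn}

\begin{defn}\label{defn_horseshoe}
The map $\phi$ has \emph{horseshoe reduction of order $\mu>0$} if some $\PGL_2(\overline F)$-conjugate of $\phi$ has the form
\begin{equation}\label{eq_horseshoe}
\Phi(z)=\kappa\,\frac{G_1(z)}{G_2(z)},\qquad v(\kappa)=-\mu,
\end{equation}
where $G_1,G_2\in\O[z]$ have degree at most $d$, and $\widetilde G_1$ is separable of degree $d$ and prime to $\widetilde G_2$.
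\end{defn}

For $x=[x':x'']$ and $y=[y':y'']$ in $\P^1(F)$, each written with integral coordinates of which one is a unit, let $\Delta(x,y)=v(x'y''-x''y')$. For integral affine points this is $v(x-y)$. We have $\Delta(x,z)\geq\min(\Delta(x,y),\Delta(y,z))$. In a coordinate exhibiting good reduction we also have $\Delta(\phi(x),\phi(y))\geq\Delta(x,y)$; see \cite[Chapter 2]{Silverman}. The next lemma is the source of the dynamical units of Narkiewicz \cite{Narkiewicz} and of Morton and Silverman \cite{MS2}.

\begin{lem}\label{lem_good}
Let $\phi$ have good reduction in the given coordinate, and let $(x_i)$ be a cycle of length $n$ in $\P^1(F)$. Then $\Delta(x_i,x_j)=\delta(i-j)$ depends only on $i-j$, and $\delta(j)=\delta(1)$ whenever $\gcd(j,n)=1$.
\end{lem}

\begin{proof}
We have $\Delta(x_{i+1},x_{j+1})\geq\Delta(x_i,x_j)$, and going once around the cycle shows that equality holds. The ultrametric inequality then gives $\delta(aj)\geq\delta(j)$ for all $a\geq1$. If $\gcd(j,n)=1$, then each of $1$ and $j$ is a multiple of the other modulo $n$.
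\end{proof}

The computation for horseshoes is standard; for $z^d+c$ it appears in \cite[Section 2]{Zhang}.

\begin{lem}\label{lem_horseshoe}
Let $\Phi$ be as in \eqref{eq_horseshoe}, and let $J$ be the set of points whose entire forward orbit lies in $\O$.
\begin{enumerate}
\item\label{h1} For distinct $x,y\in J$ there is an integer $k\geq0$ with $v(x-y)=k\mu$ and $v(\Phi^k(x)-\Phi^k(y))=0$.
\item\label{h2} A subset of $J$ in which all differences of distinct points have the same valuation has at most $d$ elements.
\item\label{h3} Every cycle of length at least $2$ lies in $J$. If $G_2=1$, then every preperiodic point other than $\infty$ lies in $J$.
\item\label{h4} Suppose that $\Phi(z)=b^{-1}\phi(bz)$ with $b\in\overline F^*$, and that $bJ$ contains two distinct points of $F$. Then $v(b)\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
\mbox{}
\begin{enumerate}
\item If $x\in J$, then $v(G_1(x))\geq\mu>0$. So $\widetilde x$ is a root of $\widetilde G_1$, and $G_2(x)$ is a unit. Write
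\begin{equation*}
G_1(x)G_2(y)-G_1(y)G_2(x)=(x-y)Q(x,y),
\end{equation*}
where $Q$ is a polynomial over $\O$. If $\widetilde x=\widetilde y$, then $Q(x,y)$ reduces to $\widetilde G_1'(\widetilde x)\widetilde G_2(\widetilde x)\neq0$. Hence
\begin{equation*}
v(\Phi(x)-\Phi(y))=v(x-y)-\mu\quad\text{whenever }v(x-y)>0.
\end{equation*}
These valuations remain non-negative under iteration, so they reach $0$ after finitely many steps.

\item If the common valuation is $k\mu$, then the images of the points under $\Phi^k$ reduce to distinct roots of $\widetilde G_1$.

\item Let $U=\P^1(\overline F)\setminus\O$. In the coordinate $w=1/z$ this is the disk $v(w)>0$, and $\Phi$ becomes $\kappa^{-1}G_2^*(w)/G_1^*(w)$, where $G_i^*(w)=w^dG_i(1/w)$. The values of $G_1^*$ on $U$ are units. So $\Phi$ maps $U$ into $U$ and increases $v(w-w')$ by at least $\mu$. Therefore $U$ contains at most one periodic point, and a cycle that meets $U$ has length $1$. If $G_2=1$ and $v(x)<0$, then $v(\Phi(x))=dv(x)-\mu<v(x)$, so $x$ is not preperiodic.

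\item If $x,y\in F$ are the two points, then by (\ref{h1}) we have $v(\phi^k(x)-\phi^k(y))=v(b)$ for some $k$. \qedhere
\end{enumerate}
\end{proof}

We normalize the cross-ratio of four distinct points by
\begin{equation*}
\lambda(p_1,p_2,p_3,p_4)=\frac{(p_1-p_2)(p_3-p_4)}{(p_1-p_4)(p_3-p_2)},
\end{equation*}
so that $1-\lambda(p_1,p_2,p_3,p_4)=\lambda(p_1,p_3,p_2,p_4)$. It is invariant under $\PGL_2$. The following observation is the key to the paper.

\begin{prop}\label{prop_cross}
Let $m$ be even, and suppose that $\phi$ has either good reduction or horseshoe reduction of order divisible by $m$. Let $(x_i)$ be a cycle of length $n$ in $\P^1(F)$. Let $j\not\equiv0\pmod n$ satisfy $\gcd(j^2-1,n)=1$, and put $\lambda=\lambda(x_0,x_1,x_j,x_{j+1})$. Then
\begin{equation*}
v(\lambda)\in m\Z\quad\text{and}\quad v(1-\lambda)\in2\Z.
\end{equation*}
\end{prop}

\begin{proof}
The four points are distinct, since $j\not\equiv0,\pm1\pmod n$. In the case of good reduction, we pass to a coordinate over $F$ exhibiting it. By Lemma \ref{lem_good},
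\begin{align*}
v(\lambda)&=2\delta(1)-\delta(j+1)-\delta(j-1)=0,\\
v(1-\lambda)&=2\delta(j)-\delta(j+1)-\delta(j-1)=2(\delta(j)-\delta(1)),
\end{align*}
and $\delta(j)$ and $\delta(1)$ are integers. In the case of horseshoe reduction of order $\mu$, we pass to the coordinate of \eqref{eq_horseshoe}. By Lemma \ref{lem_horseshoe} (\ref{h1}) and (\ref{h3}), the valuations of both cross-ratios $\lambda$ and $1-\lambda$ lie in $\mu\Z\subseteq m\Z\subseteq2\Z$.
\end{proof}

We end the section by describing the reduction of the families \eqref{eq_family}.

\begin{prop}\label{prop_family}
Let the family \eqref{eq_family} be separable at infinity with exponent $m$. Suppose that $K\subseteq F$, that the coefficients of the $a_i$ are integral at $v$, and that $a_d$ and the discriminant of $\phi_\infty$ are units. Let $t\in F$, and let $\Sigma$ be the set of preperiodic points of $\phi_t$ in $F$.
\begin{enumerate}
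\item\label{f1} If $v(t)\geq0$, then $\phi_t$ has good reduction in the coordinate $z$, and the points of $\Sigma$ are integral.
\item\label{f2} If $v(t)<0$ and $\#\Sigma\geq2$, put $e=-\rho v(t)$. Then $\phi_t$ has horseshoe reduction of order $(d-1)e$, and this order is divisible by $m$. For distinct $x,y\in\Sigma$,
\begin{equation*}
v(x-y)\in-e+(d-1)e\,\Z_{\geq0}.
\end{equation*}
Among any $d+1$ points of $\Sigma$, these valuations are not all equal.
\end{enumerate}
\end{prop}

\begin{proof}
In case (\ref{f1}), $\phi_t$ has integral coefficients and unit leading coefficient, and a point of negative valuation has an infinite orbit.

In case (\ref{f2}), choose $\tau\in\overline F$ with $\tau^s=t$ and let $b=\tau^r$, so that $v(b)=-e$. Then
\begin{equation*}
b^{-1}\phi_t(bz)=b^{d-1}G_1(z),\qquad G_1(z)=\sum_{i=0}^d a_i(\tau^s)\,\tau^{-r(d-i)}z^i.
\end{equation*}
By the definition of $\rho$, each coefficient of $G_1$ is a polynomial in $\tau^{-1}$ with integral coefficients, and $\widetilde G_1=\widetilde\phi_\infty$. So this conjugate has the form \eqref{eq_horseshoe} with $G_2=1$ and $\mu=(d-1)e$. Lemma \ref{lem_horseshoe} gives $\Sigma\subseteq bJ$, the two assertions about differences, and $e\in\Z$. Finally, $se=-rv(t)$ and $\gcd(r,s)=1$, so $r\mid e$ and $m\mid(d-1)e$.
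\end{proof}

\section{Bounding the Primitive Period}\label{sect3}
\subsection{Preliminary Results}
We use two finiteness theorems. The first is the theorem of Faltings \cite{Faltings} that a curve of genus at least $2$ has finitely many points over any number field. The second is the following special case of the main theorem of R\'emond \cite{Remond}.

\begin{thm*}[R\'emond]
Let $A$ be a polarized abelian variety over $\overline\Q$, and let $\Gamma\subset A(\overline\Q)$ be a finitely generated subgroup. Let $Z\subset A$ be a curve, none of whose components is a translate of an elliptic curve in $A$. Then $\#(Z\cap\Gamma)$ is bounded in terms of $A$, its polarization, the rank of $\Gamma$, and the degree of $Z$.
\end{thm*}

For integers $m,m'\geq2$, define
\begin{equation*}
\Lambda(m,m')=\{\lambda\in K\setminus\{0,1\}:\ v(\lambda)\in m\Z\text{ and }v(1-\lambda)\in m'\Z\text{ for all }v\notin S\}.
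\end{equation*}
The descent in the next proof is that of Darmon and Granville \cite{DG}. The use of R\'emond's theorem on a product of two genus one curves follows Zhang's treatment of $z^4+c$ in \cite{Zhang}.

\begin{prop}\label{prop_dioph}
Suppose that $m\geq4$ is even and $m'=2$, or that $m=m'\geq3$. For each $D\geq1$ there is an integer $C=C(K,S,m,m',D)$ with the following property. Let $g_1,g_2\in K(z)$ be non-constant of degree at most $D$, and suppose that $g_1$ has a simple pole $z_0$ with $g_2(z_0)\notin\{0,1,\infty\}$. Then
\begin{equation*}
\#\{z\in\P^1(K):\ g_1(z),g_2(z)\in\Lambda(m,m')\}\leq C.
\end{equation*}
\end{prop}

\begin{proof}
Let $Y$ be the smooth projective model of $u^m+w^{m'}=1$, and let $\pi=u^m:Y\to\P^1$. This is a Galois cover of degree $mm'$ over $\overline K$. Since $m'\mid m$, its ramification indices above $0$, $1$, $\infty$ are $m$, $m'$, $m$. It is unramified elsewhere. Hence the genus $g$ of $Y$ satisfies
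\begin{equation*}
2g-2=mm'\left(1-\frac2m-\frac1{m'}\right)\geq0.
\end{equation*}

For each $n$, the elements of $K^*$ whose valuations outside $S$ are divisible by $n$ lie in finitely many classes modulo $n$th powers. This follows from the finiteness of the class group and the unit theorem. So there is one number field $L\supseteq K$ in which, for all $\lambda\in\Lambda(m,m')$, $\lambda$ is an $m$th power and $1-\lambda$ is an $m'$th power. Thus
\begin{equation*}
\Lambda(m,m')\subseteq\pi(Y(L)).
\end{equation*}
If $g\geq2$, then $Y(L)$ is finite and we take $C=D\cdot\#Y(L)$.

Suppose that $g=1$. With origin $(0,1)$, $Y$ is an elliptic curve, and $\Gamma=Y(L)\times Y(L)$ is finitely generated. Let $Z_0\subset\P^1\times\P^1$ be the image of $(g_1,g_2)$, and let $Z=(\pi\times\pi)^{-1}(Z_0)$. The degree of the curve $Z\subset Y\times Y$ is bounded in terms of $D$, $m$, and $m'$. For each $z$ being counted, $(g_1(z),g_2(z))$ is the image of a point of $Z\cap\Gamma$, and at most $D$ values of $z$ give the same pair. By R\'emond's theorem, it remains to show that no component $Z'$ of $Z$ is a translate of an elliptic curve.

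Suppose that $Z'$ is such a translate. It maps onto $Z_0$, so the two projections $p_1,p_2:Z'\to Y$ are non-constant. They are maps between smooth curves of genus one, and so are unramified. By normalizing a component of $\P^1\times_{Z_0}Z'$, we obtain a smooth projective curve $T$ and non-constant maps $\alpha:T\to\P^1$ and $\beta:T\to Z'$ with
\begin{equation*}
g_i\circ\alpha=\pi\circ p_i\circ\beta\quad\text{for }i=1,2.
\end{equation*}
Choose $\xi\in\alpha^{-1}(z_0)$, and let $e_\alpha$ and $e_\beta$ be the ramification indices of $\alpha$ and $\beta$ at $\xi$. Since $z_0$ is a simple pole of $g_1$, the equation for $i=1$ gives $e_\alpha=me_\beta$. Since $\pi$ is unramified above $g_2(z_0)$, the equation for $i=2$ gives $e_\alpha\leq e_\beta$. This is a contradiction.
\end{proof}

We also need a supply of indices.

\begin{lem}\label{lem_count}
Let $I=\{-1,1,5,7\}$ and $n\geq1$, or let $I=\{0,1,3,4\}$ and $n\geq1$ be odd. If $q$ is a prime power dividing $n$, then at least $q/5$ classes $j\in\Z/n\Z$ satisfy $\gcd(j-i,n)=1$ for all $i\in I$.
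\end{lem}

\begin{proof}
The set $I$ misses a residue class modulo every prime $\ell\mid n$. This is clear for $\ell\geq5$, and is checked directly for $\ell\leq3$. So the number of suitable classes modulo $\ell^a$ is at least $\ell^{a-1}\max(1,\ell-4)$, which is at least $1$ and at least $\ell^a/5$. Now apply the Chinese Remainder Theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm_period}}
The argument has three steps.
\begin{itemize}
\item Attach to a cycle two rational functions whose degrees do not depend on its length.
\item Use Proposition \ref{prop_cross} to show that both take values in $\Lambda(m,2)$ at many points of the cycle.
\item Bound the number of these points by Proposition \ref{prop_dioph}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm_period}]
Let $(x_i)$ be a cycle in $\P^1(K)$ of length $n\geq8$. The hypotheses are invariant under conjugation by $\PGL_2(K)$, so we may assume that no $x_i$ is $\infty$. Define
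\begin{equation*}
g_1(z)=\frac{(x_0-x_1)(z-\phi(z))}{(x_0-\phi(z))(z-x_1)},\qquad
g_2(z)=\frac{(x_6-x_7)(z-\phi(z))}{(x_6-\phi(z))(z-x_7)}.
\end{equation*}
Clearing the denominator of $\phi$ shows that both have degree at most $d+1$. Since $\phi(x_1)=x_2$ differs from $x_0$ and $x_1$, the function $g_1$ has a simple pole at $x_1$. Likewise, $g_2$ has a simple pole at $x_7$. In particular, both are non-constant. Moreover, $g_2(x_1)=\lambda(x_6,x_7,x_1,x_2)$ is the cross-ratio of four distinct points, so it is not $0$, $1$, or $\infty$. Thus Proposition \ref{prop_dioph} applies, with $C=C(K,S,m,2,d+1)$.

Let $j\in\Z/n\Z$ satisfy $j\neq0,6$ and
\begin{equation*}
\gcd\big((j+1)(j-1)(j-5)(j-7),n\big)=1.
\end{equation*}
We have
\begin{equation*}
g_1(x_j)=\lambda(x_0,x_1,x_j,x_{j+1}),\qquad g_2(x_j)=\lambda(x_6,x_7,x_j,x_{j+1}).
\end{equation*}
At each $v\notin S$, apply Proposition \ref{prop_cross} to the cycle $(x_i)$ with index $j$, and to the cycle $(x_{i+6})$ with index $j-6$. It shows that $g_1(x_j)$ and $g_2(x_j)$ lie in $\Lambda(m,2)$. Hence there are at most $C$ such $j$.

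By Lemma \ref{lem_count}, every prime power $q\mid n$ satisfies $q/5-2\leq C$. So $n$ divides
\begin{equation*}
N=\operatorname{lcm}(1,2,\ldots,5C+10),
\end{equation*}
and so does every $n<8$. Finally, $\phi^N$ has at most $d^N+1$ fixed points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_period}]
Enlarge $S$ by the places dividing $d$. Let $c$ be the constant term of $\phi$, and let $v\notin S$. If $v(c)\geq0$, then $\phi$ has good reduction. Otherwise, choose $b$ with $b^d=c$. Then $b^{-1}\phi(bz)=b^{d-1}G_1(z)$ with $\widetilde G_1=z^d+1$, so $\phi$ has horseshoe reduction of order $-(d-1)v(b)$.

In case (1) we may assume that there is a $K$-rational cycle of length at least $2$. Then $v(b)\in\Z$ by Lemma \ref{lem_horseshoe} (\ref{h3}) and (\ref{h4}), and Theorem \ref{thm_period} applies with $m=d-1$. In case (2) the order is $-v(c)/2$, and Theorem \ref{thm_period} applies with $m=4$.
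\end{proof}

\subsection{Proof of Theorem \ref{thm_odd}}
For a cycle of odd length, three of its points together with $\infty$ suffice.

\begin{proof}[Proof of Theorem \ref{thm_odd}]
Choose $S$ so that the hypotheses of Proposition \ref{prop_family} hold at every $v\notin S$. Let $(x_i)$ be a $K$-rational cycle of $\phi_t$ of length $2^an'$, with $n'\geq5$ odd. The points $y_i=x_{2^ai}$ form a cycle of length $n'$ for $\phi_t^{2^a}$. Define
\begin{equation*}
g_1(z)=\frac{y_1-y_0}{z-y_0},\qquad g_2(z)=\frac{y_4-y_3}{z-y_3}.
\end{equation*}
Then $y_0$ is a simple pole of $g_1$, and $g_2(y_0)\notin\{0,1,\infty\}$.

Suppose that $j$, $j-1$, $j-3$, and $j-4$ are prime to $n'$. Each of the four numbers $g_i(y_j)$ and $1-g_i(y_j)$ is a ratio of two differences $y_p-y_q$ with $\gcd(p-q,n')=1$. Let $v\notin S$. If $v(t)\geq0$, these ratios are units, by Proposition \ref{prop_family} (\ref{f1}) and Lemma \ref{lem_good} applied to $\phi_t^{2^a}$. If $v(t)<0$, their valuations lie in $m\Z$, by Proposition \ref{prop_family} (\ref{f2}). So $g_1(y_j)$ and $g_2(y_j)$ lie in $\Lambda(m,m)$.

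By Proposition \ref{prop_dioph} and Lemma \ref{lem_count}, every prime power dividing $n'$ is at most $5C(K,S,m,m,1)$. This bounds $n'$.
\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_rational}}\label{sect4}
It remains to pass from periodic to preperiodic points. As in Doyle and Poonen \cite{DP}, this is a matter of showing that certain curves have few rational points. For a family $\phi_t$ and integers $N,k\geq1$, put $\psi_t=\phi_t^N$. By a \emph{tail curve of level $(N,k)$} we mean an irreducible component over $\overline K$ of the curve
\begin{equation*}
\psi_t^{k+1}(z)=\psi_t^k(z)
\end{equation*}
on which $\psi_t^k(z)=\psi_t^{k-1}(z)$ does not hold identically. In our families every $\phi_t$ has degree $d$, so $t$ is non-constant on each tail curve.

\begin{lem}\label{lem_passage}
Suppose that, for all $t\in K$, the primitive period of every point of $\Per(\phi_t,K)$ divides $N$. Suppose also that, for some $k$, every tail curve of level $(N,k)$ has geometric genus at least $2$. Then $\#\PrePer(\phi_t,K)$ is bounded for $t\in K$.
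\end{lem}

\begin{proof}
By Faltings's theorem, the $K$-rational points of the tail curves of level $(N,k)$ lie above a finite set $E$ of values of $t$. Let $t\notin E$ and $x\in\PrePer(\phi_t,K)$. Let $l\geq0$ be least such that $\psi_t^l(x)$ is fixed by $\psi_t$. If $l\geq k$, then $(t,\psi_t^{l-k}(x))$ lies on a tail curve of level $(N,k)$, which is impossible. So $\psi_t^k(x)=\psi_t^{k-1}(x)$. This equation has at most $d^{Nk}+d^{N(k-1)}$ solutions in $\P^1$. For each of the finitely many $t\in E$, the set $\PrePer(\phi_t,K)$ is finite by Northcott's theorem.
\end{proof}

The genus bound needed for Theorem \ref{thm_main} can be deduced from the work of Ji and Xie \cite{JX}. We give a short direct proof, which also provides an explicit level. It uses the $abc$ inequality for function fields, in the spirit of \cite{Looper1}.

\begin{prop}\label{prop_tail}
Let the family \eqref{eq_family} be separable at infinity with exponent $m\geq4$. For every $N$, every tail curve of level $(N,7d^3)$ has geometric genus at least $2$.
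\end{prop}

\begin{proof}
Let $k=7d^3$, and suppose that $X$ is the smooth projective model of a tail curve of level $(N,k)$ and has genus at most $1$. Let $F=\overline K(X)$, and define
\begin{equation*}
z_i=\psi_t^{k-i}(z)\in F\quad\text{for }0\leq i\leq k.
\end{equation*}
Then $\psi_t(z_i)=z_{i-1}$ for $i\geq1$, the point $z_0$ is fixed, and $z_1\neq z_0$. It follows that the $z_i$ are distinct. They are preperiodic for $\phi_t$, and Proposition \ref{prop_family} applies at every place $w$ of $F/\overline K$. For $1\leq p<q\leq k$, put
\begin{equation*}
\lambda_{pq}=\frac{z_q-z_p}{z_q-z_0},\qquad\text{so that}\qquad1-\lambda_{pq}=\frac{z_p-z_0}{z_q-z_0}.
\end{equation*}

First let $w(t)\geq0$, and put $n_i(w)=w(z_i-z_0)$ for $i\geq1$. The $z_i$ are integral, and applying $\psi_t$ does not decrease the valuation of a difference. Hence $n_1(w)\geq n_2(w)\geq\cdots\geq0$, and $w(z_q-z_p)\geq n_q(w)$. Conversely, applying powers of $\psi_t^{q-p}$ shows that consecutive terms of the sequence
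\begin{equation*}
z_q,\quad z_p=\psi_t^{q-p}(z_q),\quad\psi_t^{2(q-p)}(z_q),\quad\ldots
\end{equation*}
differ by elements of valuation at least $w(z_q-z_p)$. The sequence is eventually $z_0$, so $n_q(w)\geq w(z_q-z_p)$. Therefore
\begin{equation}\label{eq_finite}
w(\lambda_{pq})=0,\qquad w(1-\lambda_{pq})=n_p(w)-n_q(w)\geq0.
\end{equation}

Next let $w(t)<0$, and put $e_w=-\rho w(t)$. By Proposition \ref{prop_family} (\ref{f2}),
\begin{equation}\label{eq_infinite}
w(z_i-z_0)\geq-e_w,\qquad w(\lambda_{pq}),\ w(1-\lambda_{pq})\in(d-1)e_w\Z\subseteq m\Z.
\end{equation}
Define
\begin{equation*}
H=\sum_{w(t)<0}e_w>0,\qquad A_i=\sum_{w(t)\geq0}n_i(w).
\end{equation*}
The divisor of $z_i-z_0$ has degree zero, so
\begin{equation}\label{eq_chain}
H\geq A_1\geq A_2\geq\cdots\geq A_k\geq0.
\end{equation}

We claim that
\begin{equation}\label{eq_degree}
\deg\lambda_{pq}\leq4(A_p-A_q).
\end{equation}
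This is clear if $\lambda_{pq}$ is constant. Otherwise, since $X$ has genus at most $1$, the Riemann--Hurwitz formula gives
\begin{equation*}
\deg\lambda_{pq}\leq\#\lambda_{pq}^{-1}(\{0,1,\infty\}).
\end{equation*}
By \eqref{eq_infinite}, a pole of $t$ in this set occurs with multiplicity at least $m\geq4$, so there are at most $\frac34\deg\lambda_{pq}$ of them. By \eqref{eq_finite}, the set has at most $A_p-A_q$ other points. This proves \eqref{eq_degree}.

Now consider a block of $d$ consecutive indices $i+1,\ldots,i+d$, and a pole $w$ of $t$. The differences of the $d+1$ points $z_0,z_{i+1},\ldots,z_{i+d}$ do not all have the same valuation at $w$, by Proposition \ref{prop_family} (\ref{f2}). So for some $p<q$ in the block, $w(\lambda_{pq})$ or $w(1-\lambda_{pq})$ is non-zero. By \eqref{eq_infinite}, $w$ then occurs with multiplicity at least $e_w$ in one of the fibers of $\lambda_{pq}$ above $0$, $1$, and $\infty$. Summing over $w$ and using \eqref{eq_degree}, we obtain
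\begin{equation*}
H\leq\sum_{i<p<q\leq i+d}3\deg\lambda_{pq}\leq6d^2(A_{i+1}-A_{i+d}).
\end{equation*}
The indices $1,\ldots,k$ split into $7d^2$ blocks. Adding the corresponding inequalities and using \eqref{eq_chain} gives $7d^2H\leq6d^2H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $S$ so that the hypotheses of Proposition \ref{prop_family} hold at every $v\notin S$. Let $t\in K$, and suppose that $\phi_t$ has a $K$-rational cycle of length at least $2$. Then at each $v\notin S$ it has either good reduction or horseshoe reduction of order divisible by $m$. By Theorem \ref{thm_period}, all primitive periods divide an integer $N$ that is independent of $t$. Proposition \ref{prop_tail} and Lemma \ref{lem_passage} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
For $P(z)+t$ we have $\rho=1/d$ and $\phi_\infty=a_dz^d+1$. For $P(z)+tz$ we have $\rho=1/(d-1)$ and $\phi_\infty=a_dz^d+z$. In case (2) we have $\rho=1$, and $\phi_\infty$ is the degree $d$ part evaluated at $t=1$. In all of these cases $\phi_\infty$ is separable and $m=d-1$. In case (3), $\phi_\infty=z^2+\alpha_0$ with $\alpha_0\neq0$, and $m=\rho=\frac12\deg c$.
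\end{proof}

\begin{rem}
Over particular fields there can be a shortcut. If at one fixed prime the horseshoe never has two rational branches, then a map with a rational cycle of length at least $2$ has good reduction at that prime, and \cite{MS1} bounds the period. This is how $z^3+c$ is treated in \cite{Zhang}, and it applies to $P(z)+t$ over $\Q$ in odd degree. The shortcut disappears when $K$ is enlarged. For families such as $z^5+tz$ and $z^2-t^8$ it is unavailable already over $\Q$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm_rational}]
We first bound the primitive periods.

In case (1), write $R=R_1/R_2$, where $R_2$ is separable of degree $d$, $\deg R_1\leq d$, and $R_1$ is prime to $R_2$. Choose $S$ so that both polynomials are integral, and these properties persist after reduction, at every $v\notin S$. Put $c=t^2$. If $v(c)\geq0$, then $\phi_t$ has good reduction. If $v(c)<0$, let $M(z)=cz/(c-z)$. Then
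\begin{equation*}
M^{-1}(z)=\frac z{1+z/c},\qquad M\circ\phi_t=-c^2\left(\frac1R+\frac1c\right).
\end{equation*}
Hence $M\circ\phi_t\circ M^{-1}=-c^2G_1/G_2$, where
\begin{equation*}
G_2=(1+z/c)^dR_1(M^{-1}(z)),\qquad G_1=(1+z/c)^dR_2(M^{-1}(z))+G_2/c.
\end{equation*}
These polynomials reduce to $\widetilde R_1$ and $\widetilde R_2$, respectively. So $\phi_t$ has horseshoe reduction of order $-4v(t)$, and Theorem \ref{thm_period} applies with $m=4$.

In case (2), write $P=\sum p_iz^i$. Choose $S$ so that the $p_i$ are $S$-integers and $d$ and $p_d$ are $S$-units. Let $v\notin S$. If $v(t)\geq0$, then $\phi_t$ has good reduction. If $v(t)<0$, choose $b$ with $b^d=1/t$. Then
\begin{equation*}
b^{-1}\phi_t(bz)=b^{-(d+1)}\,\frac{z^d+\sum_ip_i(bz)^{d-i}}{z^d},
\end{equation*}
and the numerator reduces to $z^d+\widetilde p_d$. So $\phi_t$ has horseshoe reduction of order $(d+1)v(b)$. If there is a $K$-rational cycle of length at least $2$, then $v(b)\in\Z$ by Lemma \ref{lem_horseshoe} (\ref{h3}) and (\ref{h4}), and Theorem \ref{thm_period} applies with $m=d+1$.

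For the tail curves we use \cite[Theorem 1.2]{JX}. It states that, in a one-parameter family of endomorphisms of $\P^1$ that is neither isotrivial nor a flexible Latt\`es family, the gonality, and hence the genus, tends to infinity along any sequence of distinct components of the curves $\phi_t^a(z)=\phi_t^b(z)$, $a>b\geq0$. In an isotrivial or flexible Latt\`es family the multipliers of the fixed points are constant. In our two families every $z$ with finitely many exceptions is a fixed point of some member, with multiplier $R'(z)$ or $-P'(1/z)/z^2$, and neither function is constant. So the theorem applies. For fixed $N$, tail curves of different levels $(N,k)$ are distinct, and therefore all of them have genus at least $2$ once $k$ is large. Lemma \ref{lem_passage} completes the proof.
\end{proof}

\end{document}
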